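\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\gge}{\succcurlyeq}

\begin{document}

\title{On certain cubic forms with a single singular point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Manin--Peyre conjecture is proved, with a power saving, for a family of cubic hypersurfaces with exactly one singular point, in every dimension from four upwards.
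\end{abstract}

\maketitle

\section{Introduction}

\subsection{Principal results}

This paper establishes the conjectures of Manin and Peyre for the cubic hypersurfaces $X\subset\PP^{n-1}$ given by
\begin{equation}\label{F}
F(x,w,t,\by)=xt^2+t\bigl(w^2+Q(\by)\bigr)+C(\by)=0 .
\end{equation}
Here $\by=(y_1,\dots,y_m)$ with $m=n-3\ge3$, the integral quadratic form $Q$ is arbitrary, and $C$ is any non-singular integral cubic form. Each of these hypersurfaces is smooth away from one point. The case of most interest is $n=6$. As far as we know, it supplies the first cubic fourfolds with isolated singularities whose rational points of bounded height can be counted asymptotically.

We allow the height to be taken in any system of coordinates. Let $G$ be an integral cubic form that arises from a non-zero rational multiple of $F$ by a substitution in ${\rm GL}_n(\Q)$, and identify the hypersurface $G=0$ with $X$. A point represented by a primitive zero $\bz\in\Z^n$ of $G$ has anticanonical height $H(\bz)=\max|z_j|^m$. Let $X^\circ\subset X$ be the open set where $t\neq0$, and let $N(P)$ be the number of points in $X^\circ(\Q)$ of height at most $P$. Some restriction of this kind is needed. When $n=6$, each rational point on the curve $C=0$ gives a plane in $X\setminus X^\circ$, and this plane alone has $\gg P$ points of height at most $P$.

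The affine cone $G=0$ carries the Leray measure $d\bz/dG$ at every place. Write $\sigma_\infty$ for the measure of its intersection with $[-1,1]^n$, and $\sigma_p$ for the measure of its intersection with $\Z_p^n$.

\begin{thm}\label{thm1}
Let $n\ge6$. There is a number $\delta>0$, depending only on $n$, such that
\[
N(P)=cP+O(P^{1-\delta}),
\]
where
\begin{equation}\label{const}
c=\frac{\sigma_\infty}{2\zeta(m)}\prod_p\sigma_p .
\end{equation}
The product converges absolutely, and $c>0$.
\end{thm}

The family \eqref{F} has a description free of coordinates, and its members share the divisor theory of a smooth cubic.

\begin{thm}\label{thm2}
{\rm (i)} A cubic hypersurface over $\Q$ of dimension at least $4$ can be brought into the shape \eqref{F} if and only if its singularities are isolated, and the tangent cone at one of them is a double hyperplane that meets the hypersurface in a cone with a vertex of positive dimension.\\
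{\rm (ii)} The hypersurface $X$ has exactly one singular point. This point is terminal, and the geometric divisor class group of $X$ is generated by a hyperplane section.\\
{\rm (iii)} The automorphism group of $X$ has dimension at most $2$.
\end{thm}

The conjectures of Manin \cite{FMT} and Peyre \cite{P} were extended to singular varieties of this kind by Batyrev and Tschinkel \cite{BT}. Part (ii) explains why no logarithm appears in Theorem \ref{thm1}, and we check in Chapter \ref{peyre} that \eqref{const} is the predicted constant.

Earlier work on cubic hypersurfaces of dimension four or more is of two kinds. The circle method deals with mild singularities but needs many variables. Hooley \cite{H1,H4} treats forms in nine variables with at worst ordinary double points, Vaughan's method \cite{V1} handles diagonal forms in eight, and the recent proof of the Artin--Davenport conjecture \cite{BBGW} concerns ten. For six variables even square-root cancellation on the minor arcs would not suffice, and Wang's theorem \cite{W} on the Fermat fourfold rests on several unproved hypotheses, among them the Riemann hypothesis for Hasse--Weil $L$-functions.

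Results of the second kind concern special hypersurfaces with many singularities. Blomer, Br\"udern and Salberger \cite{BBS} obtained an asymptotic formula with a power saving for the fourfold $x_1y_2y_3+x_2y_1y_3+x_3y_1y_2=0$, and Destagnol \cite{Des} extended it to higher degree. Other cubic fourfolds with a known asymptotic formula are the toric ones \cite{BT1}, those of the shape $x^3=Q(\by)z$ \cite{LWZ}, the chordal cubic \cite{Der}, and the hypersurface $x_1y_1^2+x_2y_2^2+x_3y_3^2=0$ of Browning, Munshi and Wang \cite{BMW}. All of these have a singular locus of positive dimension. The fourfold in \cite{BBS} compactifies $\mathbb{G}_a^2\times\mathbb{G}_m^2$, and compactifications of solvable groups have now been treated in general by Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT}. By Theorem \ref{thm2}(iii), no group acts on our hypersurfaces with a dense orbit. They also have moduli, because the cubic $C=0$ can be recovered from $X$.

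In \cite{BBS} the strong form of Manin's conjecture is understood as a statement on the height zeta function. Partial summation turns Theorem \ref{thm1} into such a statement.

\begin{thm}\label{thm3}
The series $\sum_{\bz\in X^\circ(\Q)}H(\bz)^{-s}$ continues meromorphically to the half plane ${\rm Re}\,s>1-\delta$. Its only pole there is a simple one at $s=1$, with residue $c$.
\end{thm}

\subsection{The methods}

For fixed $t$, the equation \eqref{F} amounts to the congruence
\begin{equation}\label{cong}
C(\by)+t\bigl(w^2+Q(\by)\bigr)\equiv0\pmod{t^2},
\end{equation}
and the variables typically have the size of $t$, which is the square root of the modulus. One expects about $|t|^{m-1}$ solutions. Completing the sum gives an error of order $|t|^m$, even with square-root cancellation in all complete sums. Nevertheless we obtain an asymptotic formula for each square-free modulus separately, prime moduli included. This is Theorem \ref{thm5} in Chapter \ref{congruence}.

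The proof begins by covering the solutions of $C(\by)\equiv0\bmod t$ with lattices, one for each projective point modulo $t$. This step is familiar from the theory of binary forms, see \cite{Dan}. On each lattice, $C(\by)/t$ is congruent modulo $t$ to $\lambda^2\ell$, with two linear forms $\lambda$ and $\ell$. A real analogue of this linearization occurs in work of Elkies \cite{E}. We then have to show that the square roots of these values are equidistributed.

The non-zero frequencies are treated by Poisson summation, which produces a cubic Weyl sum over a second lattice, attached to the tangent hyperplane of $C=0$. If this sum were large, its coefficients would determine a vector in the first lattice that is too short to exist. The zero frequency is a character sum over a generalized arithmetic progression. Here we use the method of Burgess \cite{Bu} and bound the multiplicative energy by the geometry of numbers, in the spirit of \cite{Ch,Ko,AS}. The second lattice enters again, to control the successive minima.

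The cone in Theorem \ref{thm2}(i) is essential for this argument, and the singular point is far from being a node. We prove nothing about smooth cubic fourfolds.

\subsection{Further applications}

The argument also locates the integral zeros at the real place and in residue classes. Given $w,t,\by$ with $t\ne0$, let $\bz(w,t,\by)$ be the unique zero of $F$ with these coordinates. In this parametrization the Leray measure of $F$ at a place $v$ is
\[
\mu_v=|t|_v^{-2}\,dw\,dt\,d\by .
\]
For a Lipschitz function $W$, let $\|W\|$ be the sum of its supremum norm and its Lipschitz constant.

\begin{thm}\label{thm4}
There is a number $\delta'>0$, depending only on $n$, with the following property. Fix $M\in\mathbb{N}$ and $\bz_0\in\Z^n$. Then, for all $B\ge1$ and all Lipschitz functions $W$ supported in $[-1,1]^n$,
\[
\sum_{\substack{\bz\in\bz_0+M\Z^n\\ F(\bz)=0,\ t\ne0}}W\Bigl(\frac{\bz}{B}\Bigr)
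=B^m\Bigl(\int W\,d\mu_\infty\Bigr)\prod_p\mu_p(\bz_0+M\Z_p^n)+O\bigl(\|W\|B^{m-\delta'}\bigr).
\]
\end{thm}

This is the formula of Hardy and Littlewood. If $C$ has no non-trivial rational zero, then only $O(B^2)$ zeros of $F$ in the box have $t=0$, and the condition $t\neq0$ may be dropped. For instance, the formula holds for the full set of integral zeros of
\[
xt^2+tw^2+3y_1^3+4y_2^3+5y_3^3 .
\]

\subsection{Leitfaden}

Theorem \ref{thm2} is proved in Chapter \ref{geometry}. Chapter \ref{peyre} compares \eqref{const} with the conjecture and studies the local densities. The two lattices are introduced in Chapter \ref{lattices}. In Chapter \ref{upper} we discard the values of $t$ that are small or far from square-free. The main work is in Chapter \ref{congruence}, where the solutions of \eqref{cong} are counted. Theorems \ref{thm4} and \ref{thm1} are deduced in Chapter \ref{final}.

We write $(a;b)$ for the greatest common divisor, $|\cdot|$ for the maximum norm, and $e(\alpha)=\exp(2\pi i\alpha)$. For real $\alpha$, the distance to the nearest integer is $\|\alpha\|$. A bar denotes an inverse to the modulus at hand. We fix a multiple $\Delta$ of $6M$ such that $C$ is non-singular modulo every prime $p\nmid\Delta$. Implied constants may depend on $F$, $G$, $\Delta$ and $\eps$.

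\section{The singular point}\label{geometry}

In this chapter we prove Theorem \ref{thm2}.

(i) Consider a cubic hypersurface with the stated property at a point $o$, at first over $\overline\Q$. Put $o=(1:0:\dots:0)$ and let $t^2=0$ be the tangent cone. After adding a linear form to $x$, the equation reads $xt^2+tQ_0(\bu)+C_0(\bu)=0$. The vertex of the section $t=0$ contains $o$ and one further point. Hence we can write $\bu=(w,\by)$ in such a way that $C_0=C(\by)$. The singular locus is given by
\[
t=0,\qquad \nabla C(\by)=\mathbf{0},\qquad Q_0(w,\by)=0,
\]
with $x$ arbitrary. It is therefore finite if and only if $Q_0(1,\mathbf{0})\ne0$ and $C$ is non-singular, and it then consists of $o$ alone. It follows that $o$, the tangent hyperplane and the vertex are defined over $\Q$, so the coordinates may be chosen rationally. Completing the square in $w$ and rescaling, we arrive at \eqref{F}. The same computation proves the converse and the first statement in (ii).

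(ii) The variety $X$ is normal, $X^\circ$ is an affine space, and the hyperplane section $t=0$ is geometrically integral. This determines the class group.

Next, intersect $X$ with $w=0$, and then restrict $\by$ to general subspaces of dimension $m-1,\dots,2$. This gives a chain of hyperplane sections through $o$, each with an isolated singularity there. The last one has the local equation $t^2+tQ+C=0$ with a separable binary cubic form $C$. This is a $D_4$ singularity, hence canonical. Let $S\subset Y$ be consecutive members of the chain, with $S$ canonical at $o$. By inversion of adjunction \cite[Theorem 5.50]{KM}, the pair $(Y,S)$ is purely log terminal at $o$. Its discrepancies are integers, so $a(E,Y,S)\ge0$ for every exceptional divisor $E$ with centre $o$. Thus
\[
a(E,Y)=a(E,Y,S)+{\rm ord}_E(S)\ge1,
\]
and $Y$ is terminal at $o$. By induction, so is $X$.

(iii) By (ii), every automorphism is linear. It preserves $o$, the hyperplane $t=0$ and the line $t=0$, $\by=\mathbf{0}$. The smooth cubic $C=0$ has only finitely many linear automorphisms. An element of the identity component, scaled so that it fixes $t$, therefore acts by $\by\mapsto\alpha\by+t\bv$ and $w\mapsto\beta w+\gamma t+l(\by)$ with a linear form $l$, and it multiplies $F$ by $\alpha^3$. Comparing the terms that are linear in $t$, we find
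\[
\beta^2=\alpha^3,\qquad l=0,\qquad \bv\cdot\nabla C=(\alpha-1)Q .
\]
The partial derivatives of $C$ are linearly independent, so $\alpha$ determines $\bv$. The image of $x$ is determined by the images of the other variables. Only the two parameters $\alpha$ and $\gamma$ remain.

\section{Peyre's conjecture}\label{peyre}

\subsection{The predicted constant}

Let $f:\tilde X\to X$ be a resolution that is an isomorphism over $U=X\setminus\{o\}$, and put $L=-f^*K_X=f^*\mathcal{O}(m)$. By Theorem \ref{thm2}(ii), the class $K_{\tilde X}+L$ is a combination of all exceptional divisors with positive coefficients, and the geometric Picard group of $U$ is $\Z$ with trivial Galois action. In this situation the prediction of \cite{BT} is
\[
N(P)\sim\frac1m\,\tau_\infty\prod_p\Bigl(1-\frac1p\Bigr)\tau_p\cdot P,
\]
where $\tau_v$ is the Tamagawa volume of $U(\Q_v)$ for the height $H$. There is no contribution from the Brauer group, because $U$ contains an affine space as a dense open subset.

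On each line through the origin, the Leray measure is the product of $|r|_v^{m-1}dr$ and the Tamagawa measure; compare \cite[\S5]{P}. Integration over $r$ gives
\[
\sigma_\infty=\frac2m\,\tau_\infty,\qquad \sigma_p=\frac{1-p^{-1}}{1-p^{-m}}\,\tau_p .
\]
Hence the predicted constant is \eqref{const}.

\subsection{Local densities}

For a finite place $v=p$, put $\mathcal{O}_v=\Z_p$ and $p_v=p$. For the real place, put $\mathcal{O}_v=[-1,1]$ and $p_v=2$.

\begin{lem}\label{measure}
Let $t\in\mathcal{O}_v$, $u\in\Q_v$, and let $k\ge0$ be an integer. The set of $\by\in\mathcal{O}_v^m$ with $|C(\by)+tQ(\by)+u|_v\le p_v^{-k}$ has measure
\[
O\bigl((k+1)p_v^{-k}+|t|_v^3\bigr),
\]
uniformly in $v,t,u,k$.
\end{lem}

\emph{Proof.} Put $f=C+tQ+u$. Since $C$ is non-singular, $|\nabla C(\by)|_v\gg|\by|_v^2$ uniformly in $v$. Hence there is a constant $K$ such that $|\nabla f(\by)|_v\gg|\by|_v^2$ whenever $|\by|_v\ge K|t|_v$. As $m\ge3$, the points with $|\by|_v<K|t|_v$ or $|\by|_v^3\le p_v^{-k}$ make an acceptable contribution.

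The other points lie in $O(k+1)$ shells $|\by|_v\asymp Y$ with $Y\le1$. Consider the part of such a shell where $|\partial f/\partial y_i|_v\gg Y^2$, and fix all variables but $y_i$. The logarithmic derivative of $f$ shows that $y_i$ is within $O(p_v^{-k}Y^{-2})$ of one of at most three roots in $\overline\Q_v$. The shell therefore contributes $O(Y^{m-3}p_v^{-k})$.\\

Taking $t=u=0$ at the finite places, we obtain
\begin{equation}\label{rho}
\#\{\by\bmod k:\ k\mid C(\by)\}\ll k^{m-1+\eps}\qquad(k\in\mathbb{N}).
\end{equation}
At the real place, the lemma shows that for $0<|t|\le1$ one has
\begin{equation}\label{real}
t^{-2}\vol\{(w,\by):\ |\bz(w,t,\by)|\le1\}\ll\log(2/|t|).
\end{equation}
In particular, bounded sets have finite measure with respect to $\mu_\infty$.

For a non-zero $t\in\Z_p$ let
\[
\gamma_p(t)=|t|_p^{-2}\vol\{(w,\by)\in\Z_p^{m+1}:\ \bz(w,t,\by)\in\bz_0+M\Z_p^n\}.
\]
The integral of $\gamma_p$ over $\Z_p$ is $\mu_p(\bz_0+M\Z_p^n)$. For an integer $t\ne0$ put $\gamma(t)=\prod_p\gamma_p(t)$ and
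\[
\mathcal{S}_t=\{(w,\by)\in\Z^{m+1}:\ \bz(w,t,\by)\in\bz_0+M\Z^n\}.
\]
If $x_0$ is the first coordinate of $\bz_0$, then $\mathcal{S}_t$ is defined by $F(x_0,w,t,\by)\equiv0\bmod Mt^2$ and by conditions on $w,t,\by$ modulo $M$. It has density $\gamma(t)t^{-2}$.

We have $\gamma_p(t)=1$ for $p\nmid Mt$, and Lemma \ref{measure} gives $\gamma_p(t)\ll v_p(t)+1$ in all cases. Hence $\gamma(t)\ll|t|^\eps$. Now suppose that $p\nmid\Delta$ and $p\,\|\,t$, and let $\mathcal{C}(p)$ be the set of projective zeros of $C$ over $\mathbb{F}_p$. A vector with $p\mid\by$ solves \eqref{cong} modulo $p^2$ if and only if $p\mid w$. Counting the other solutions by Hensel's lemma, and using the Lang--Weil estimate, we find that
\begin{equation}\label{gammap}
\gamma_p(t)=p^{1-m}\bigl(1+(p-1)\#\mathcal{C}(p)\bigr)=1+O(p^{-1/2}).
\end{equation}

\begin{lem}\label{mean}
The product $\mathfrak{S}=\prod_p\mu_p(\bz_0+M\Z_p^n)$ converges absolutely, and for $T\ge1$ and either sign one has
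\[
\sum_{0<\pm t\le T}\gamma(t)=\mathfrak{S}T+O(T^{11/12}).
\]
\end{lem}

\emph{Proof.} Let $\mathbf{1}_{p,j}$ be the indicator function of $v_p(t)=j$. For $p\mid M$ and $j\ge0$ put $\beta_{p,j}=\gamma_p\mathbf{1}_{p,j}$. For $p\nmid M$ put $\beta_{p,0}=1$ and $\beta_{p,j}=(\gamma_p-1)\mathbf{1}_{p,j}$ when $j\ge1$. Then $\gamma=\sum_{k\ge1}\beta_k$ with $\beta_k=\prod_p\beta_{p,v_p(k)}$. The function $\beta_k$ has period $Mk^2$ and is supported on the multiples of $k$. By \eqref{gammap} it is $O(k^\eps k_1^{-1/2})$, where $k_1$ is the product of the primes $p\,\|\,k$. Rankin's trick gives
\[
\sum_{k>K}k^{\eps-1}k_1^{-1/2}\ll K^{-1/3}.
\]
Hence the mean values of the $\beta_k$ form an absolutely convergent series, with Euler product $\mathfrak{S}$, and the sum in question is $\mathfrak{S}T+O(K^{3+\eps}+TK^{-1/3})$. We take $K=T^{1/4}$.

\section{The tangent lattices}\label{lattices}

We use the following facts from the geometry of numbers (see \cite{Ca} and \cite[Lemma 2]{Sch}). Let $m_1\le\dots\le m_m$ be the successive minima of a lattice of determinant $D$ in $\R^m$. Then $m_1\cdots m_m\asymp D$, the lattice has a basis of vectors of length $O(m_m)$, and the first minimum of the dual lattice is $\asymp1/m_m$. Any cube of side $Y$ contains
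\begin{equation}\label{count}
\frac{Y^m}{D}+O\Bigl(\max_{0\le j<m}\frac{Y^j}{m_1\cdots m_j}\Bigr)
\end{equation}
lattice points. The implied constants depend only on $m$.

Throughout this chapter $q$ is cube-free and coprime to $\Delta$, and $q_0$ is the product of its prime divisors. Let $\mathcal{C}(q)$ be the set of solutions of $C(\by)\equiv0\bmod q$ with $(\by;q)=1$, taken up to multiplication by units. By \eqref{rho} it has $O(q^{m-2+\eps})$ elements. By Hensel's lemma we may represent each element by a vector $\ba\in\Z^m$ with $q^2\mid C(\ba)$. Put $\bg=\nabla C(\ba)$. Then $(\bg;q)=1$, and $q^2\mid\ba\cdot\bg$ by Euler's identity. The lattices
\[
\Lambda=\Z\ba+q\Z^m,\qquad\Gamma=\Z\bg+q\Z^m
\]
have determinant $q^{m-1}$, and each of them has exactly $q$ points in any half-open cube of side $q$. We define homomorphisms $\lambda,\ell:\Lambda\to\Z/q\Z$ and $\eta,\xi:\Gamma\to\Z/q\Z$ by
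\begin{align*}
\lambda(j\ba+q\bu)&=j, & \ell(j\ba+q\bu)&=\bg\cdot\bu,\\
\eta(j\bg+q\bu)&=j, & \xi(j\bg+q\bu)&=\ba\cdot\bu .
\end{align*}
Both pairs $(\lambda,\ell)$ and $(\eta,\xi)$ map onto $(\Z/q\Z)^2$. With a star denoting the dual lattice, their kernels are
\begin{equation}\label{kernel}
\begin{split}
\ker(\lambda,\ell)&=\{q\bu:\ \bu\in\Z^m,\ q\mid\bg\cdot\bu\}=q^2\Gamma^*,\\
\ker(\eta,\xi)&=\{q\bu:\ \bu\in\Z^m,\ q\mid\ba\cdot\bu\}=q^2\Lambda^* .
\end{split}
\end{equation}
For $\by\in\Lambda$ and $\bc\in\Gamma$, direct expansion gives the two identities on which the paper rests:
\begin{align}
C(\by)&\equiv q\,\lambda(\by)^2\ell(\by)\pmod{q^2},\label{id1}\\
\bc\cdot\by&\equiv q\bigl(\xi(\bc)\lambda(\by)+\eta(\bc)\ell(\by)\bigr)\pmod{q^2}.\label{id2}
\end{align}
A vector $\by$ with $(\by;q)=1$ and $q\mid C(\by)$ lies in $\Lambda$ for exactly one $\ba\in\mathcal{C}(q)$. A vector $\by\in\Lambda$ is coprime to $q$ if and only if $\lambda(\by)$ is a unit.

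\begin{lem}\label{good}
Let $V\ge1$. For all but $O(V^mq_0^{-1}q^{m-2+\eps})$ points $\ba\in\mathcal{C}(q)$, both $\Lambda$ and $\Gamma$ have a basis of vectors of length $O(q/V)$.
\end{lem}

\emph{Proof.} By \eqref{kernel} and duality, the conclusion holds unless there is an integer vector $\bu$ with $0<|\bu|\le V$ such that $q$ divides $\bu\cdot\ba$ or $\bu\cdot\nabla C(\ba)$. Fix $\bu$ and a prime $p\mid q$ with $p\nmid\bu$. Since $C$ is non-singular modulo $p$, it is absolutely irreducible, and $\bu\cdot\by$ and $\bu\cdot\nabla C(\by)$ are non-zero forms of degree less than $3$. Each of them therefore vanishes at only $O(p^{m-3})$ points of $\mathcal{C}(p)$. A point of $\mathcal{C}(p)$ has $p^{m-2}$ lifts to $\mathcal{C}(p^2)$. Hence $\bu$ accounts for $O((\bu;q_0)q_0^{-1}q^{m-2+\eps})$ points $\ba$. The sum of $(\bu;q_0)$ over $0<|\bu|\le V$ is $O(V^m)$.

\begin{lem}\label{unit}
Suppose that a lattice in $\R^m$ has a basis of vectors of length $O(R)$, and that $\ell$ is a homomorphism from it onto $\Z/q\Z$. Then it contains a vector $\be$ with $|\be|\ll q^\eps R$ for which $\ell(\be)$ is a unit.
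\end{lem}

\emph{Proof.} Consider the combinations of the basis vectors with coefficients in $\{1,\dots,K\}$. For $d\mid q$, the condition $d\mid\ell$ confines the coefficients to a sublattice of $\Z^m$ of index $d$. By \eqref{count} and M\"obius inversion, $\ell$ is a unit for $K^m\varphi(q)/q+O(2^{\omega(q)}K^{m-1})$ of these combinations. This number is positive for some $K\ll q^\eps$.

\section{Preliminary upper bounds}\label{upper}

For $t\ne0$ write $|t|=t_0t_1$, where $t_1$ is the product of the primes $p\nmid\Delta$ with $p\,\|\,t$. We show that few zeros of $F$ have $|t|$ small or $t_0$ large. Some care is needed, because a quadratic congruence has many roots modulo $p^2$ when these are divisible by $p$. The next lemma shows that this happens rarely.

\begin{lem}\label{square}
Let $q$ be cube-free and coprime to $\Delta$, let $d\mid q$ be square-free, and let $b\in\Z$. A cube of side $q$ contains $O(q^{m-1+\eps}d^{-1/(2m)})$ integer vectors $\by$ with
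\[
(\by;q)=1,\qquad C(\by)+bqQ(\by)\equiv0\pmod{dq}.
\]
\end{lem}

\emph{Proof.} Apply Lemma \ref{good} with $V=d^{1/(2m)}$. The exceptional lattices contain $O(q^{m-1+\eps}d^{-1/2})$ points of the cube in total. On any other lattice $\Lambda$, the conditions imply $\ell(\by)\equiv-bQ(\ba)\bmod d$ by \eqref{id1}. Take $\be$ from Lemma \ref{unit}. As $\by$ runs over the solutions in $\Lambda$ and $0\le j<V$, the vectors $\by+j\be$ are distinct, because $\ell$ modulo $d$ determines $j$. They lie in $\Lambda$ and in a cube of side $O(q^{1+\eps})$. Hence $\Lambda$ contains $O(q^{1+m\eps}/V)$ solutions, and the lemma follows.\\

Let $E(t)$ be the number of integral zeros $\bz$ of $F$ with $|\bz|\le B$ and with the given value of $t$.

\begin{lem}\label{tails}
For $1\le T\le B$ and $Y\ge1$ one has
\[
\sum_{0<|t|\le T}E(t)\ll B^{m+\eps}\Bigl(\frac TB\Bigr)^{1/2},\qquad
\sum_{\substack{|t|>T\\ t_0>Y}}E(t)\ll\frac{B^{m+1+\eps}}{T\,Y^{1/(50m)}} .
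\]
\end{lem}

\emph{Proof.} By symmetry we may suppose that $0<t\le B$. At a zero of $F$ we have $t\mid C(\by)$, and with $u=C(\by)/t+Q(\by)$ we have
\begin{equation}\label{wcond}
w^2\equiv-u\pmod t,\qquad|w^2+u|\le Bt .
\end{equation}
Modulo a prime power $p^j$ this congruence has $O(p^{[j/2]})$ roots, of which $O(1)$ are coprime to $p$.

For the first estimate, note that $C(\by)\ll tB^2$. Cover this part of $[-B,B]^m$ by disjoint cubes of side $t$. The bound $C(\by)\ll tB^2$ holds throughout these cubes, so by Lemma \ref{measure} there are $O(B^\eps(B/t)^{m-1})$ of them. By \eqref{rho}, this leaves $O(B^{m-1+\eps})$ choices for $\by$. By \eqref{wcond}, $w$ then lies in one of two intervals of length $O((Bt)^{1/2})$. If $r(t)^2$ is the largest square dividing $t$, we obtain
\[
E(t)\ll B^{m-1+\eps}r(t)(B/t)^{1/2}.
\]
Since $\sum_{t\le T}r(t)t^{-1/2}\ll T^{1/2+\eps}$, the first estimate follows.

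For the second, write $t_0=ck^2$, where $k$ is the product of the primes $p\nmid\Delta$ with $p^2\,\|\,t$. Every prime $p\mid c$ then satisfies $p\mid\Delta$ or $p^3\mid c$. Given a zero, let $s$ be the product of the primes $p\mid kt_1$ with $p\mid\by$, and let $d$ be the product of the primes $p\mid k$ with $p\nmid\by$ and $p\mid w$. There are $O(t^\eps)$ possible pairs $s,d$, and we fix one. For each $\by$, the number of choices for $w$ is
\[
\ll B^{1+\eps}t^{-1}c^{1/2}sd .
\]
Let $q$ be the largest divisor of $k^2t_1$ coprime to $s$, so that $cqs\le t\le cqs^2$. Write $\by=s\by'$. Then $|\by'|\le B/s$ and $cq\mid C(\by')$. By \eqref{rho}, the number of choices for $\by'$ is
\[
\ll B^{m+\eps}s^{-m}(cq)^{-1}\le B^{m+\eps}(st)^{-1}.
\]
We also have $(\by';q)=1$ and $d\mid u$, whence $C(\by')+bqQ(\by')\equiv0\bmod dq$ with $b=\bar s\,t/q$. Lemma \ref{square} therefore gives the alternative bound $B^{m+\eps}(st)^{-1}cd^{-1/(2m)}$ for the number of $\by'$. Using $\min(1,x)\le x^{1/12}$ and $d\le k$, we conclude that
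\[
E(t)\ll B^{m+1+\eps}t^{-2}c^{7/12}k^{1-1/(24m)} .
\]
The sum of $t^{-2}$ over the multiples $t>T$ of $ck^2$ is $O((ck^2T)^{-1})$. It remains to observe that the series
\[
\sum_{c,k}c^{-5/12}k^{-1-1/(24m)}(ck^2)^{1/(50m)}
\]
converges, because $c$ is cube-full away from $\Delta$ and $\frac5{12}-\frac1{50m}>\frac13$.

\section{A cubic congruence}\label{congruence}

\subsection{Counting with weights}

This chapter is devoted to the following result.

\begin{thm}\label{thm5}
There is a number $\tau>0$, depending only on $m$, with the following property. Let $q$ be square-free and coprime to $\Delta$, let $(b;q)=1$, and let $\mathcal{B}\subset\R^{m+1}$ be a product of half-open intervals of length at most $q$. Then the number of integer points $(w,\by)\in\mathcal{B}$ with
\begin{equation}\label{cong2}
C(\by)+bq\bigl(w^2+Q(\by)\bigr)\equiv0\pmod{q^2}
\end{equation}
is
\[
\frac{\vol\mathcal{B}}{q^{m+1}}\prod_{p\mid q}\bigl(1+(p-1)\#\mathcal{C}(p)\bigr)+O(q^{m-1-\tau}).
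\]
The implied constant does not depend on $b$ or $\mathcal{B}$.
\end{thm}

By \eqref{gammap}, the main term is $\vol\mathcal{B}$ times the density of the solutions.

Let $\kappa>0$ be small in terms of $m$. We may suppose that $q$ is large in terms of $\kappa$ and $F$. We write $A\lle A'$ or $A'\gge A$ if $A\ll q^{K\kappa}A'$ for some $K$ that depends only on $m$. Put
\[
N=q^{1/m}.
\]
Call $\ba\in\mathcal{C}(q)$ \emph{good} if it satisfies the conclusion of Lemma \ref{good} with $V=Nq^{-\kappa}$. All but $O(q^{m-2-\kappa})$ points are good. Until Section \ref{remove} we fix a good point. Since $\Lambda$ and $\Gamma$ have determinant $(q/N)^m$, Cramer's rule gives the following.
\begin{equation}\label{bases}
\parbox{0.85\textwidth}{The lattices $\Lambda$ and $\Gamma$ have bases of length $\lle q/N$ whose dual bases have length $\lle N/q$. Every non-zero vector of $\Lambda$ has length $\gge q/N$.}
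\end{equation}

Let $\by\in\Lambda$ be coprime to $q$. By \eqref{id1}, the solutions of \eqref{cong2} are the numbers $w\equiv\lambda(\by)r\bmod q$, where $r$ satisfies
\begin{equation}\label{roots}
b\bigl(r^2+Q(\ba)\bigr)+\ell(\by)\equiv0\pmod q .
\end{equation}
Let $\Omega:\R^m\to[0,1]$ be a smooth function supported in a cube of side $O(q)$ with centre $\by_0$, whose partial derivatives of order $j$ are $O_j(q^{(\kappa-1)j})$. For $h\in\Z$ and $s\mid q$ we consider
\[
S(h,s)=\sum_{\substack{\by\in\Lambda\\ s\mid\lambda(\by)}}\Omega(\by)\sum_{\substack{r\bmod q\\ \eqref{roots}}}e\Bigl(\frac{h\lambda(\by)r}{q}\Bigr).
\]
The savings in the next two lemmas are measured by
\[
\theta=\frac1{8m(m+1)^3},
\]
which does not depend on $\kappa$.

\subsection{The non-zero frequencies}

\begin{lem}\label{weyl}
If $1\le h\le q^\kappa$, then $S(h,s)\lle q^{1-\theta/5}$.
\end{lem}

\emph{Proof.} The indicator function of $s\mid\lambda(\by)$ is an average of characters of $\Lambda$, and each of these has the form $e(\boldsymbol\alpha\cdot\by)$ with $\boldsymbol\alpha\in\R^m$. It suffices to bound the sum $S$ in which the divisibility condition is replaced by such a factor.

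We detect \eqref{roots} by additive characters. The sum over $r$ becomes
\[
\frac1q\sum_{\xi,\eta\bmod q}K(\xi,\eta)\,e\Bigl(\frac{\xi\lambda(\by)+\eta\ell(\by)}q\Bigr),\qquad
K(\xi,\eta)=\sum_{\substack{r\bmod q\\ hr\equiv\xi\bmod q}}e\Bigl(\frac{b\eta(r^2+Q(\ba))}q\Bigr).
\]
By \eqref{id2} and \eqref{kernel}, the vectors $\boldsymbol\zeta\in\R^m$ with $\boldsymbol\zeta\cdot\by\equiv(\xi\lambda(\by)+\eta\ell(\by))/q\bmod1$ for all $\by\in\Lambda$ are exactly the vectors $\bc/q^2$ with $\bc\in\Gamma$, $\xi(\bc)=\xi$ and $\eta(\bc)=\eta$. Define $\psi$ by
\[
\int_{\R^m}\Omega(\by)e(\boldsymbol\zeta\cdot\by)\,d\by=q^me(\boldsymbol\zeta\cdot\by_0)\psi(q\boldsymbol\zeta).
\]
Partial integration shows that $\psi(\bv)$ and $\nabla\psi(\bv)$ are $O((1+q^{-\kappa}|\bv|)^{-m-1})$. Poisson summation over $\Lambda$ now gives
\begin{equation}\label{dual}
|S|=\Bigl|\sum_{\bc\in\Gamma}\psi\Bigl(q\boldsymbol\alpha+\frac\bc q\Bigr)e\Bigl(\frac{\bc\cdot\by_0}{q^2}\Bigr)K\bigl(\xi(\bc),\eta(\bc)\bigr)\Bigr| .
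\end{equation}
Write $q=h_0q_1$ with $h_0=(h;q)\le q^\kappa$. By the Chinese remainder theorem,
\[
K(\xi,\eta)=K_0(\xi,\eta)\,e\Bigl(\frac{\beta\eta\xi^2+\beta'\eta}{q_1}\Bigr),
\]
where $\beta,\beta'$ are integers with $(\beta;q_1)=1$, and $K_0$ has period $h_0$ and is bounded by $h_0$.

Let $\bc_1,\dots,\bc_m$ be a basis of $\Gamma$ as in \eqref{bases}. Let $\mathcal{D}$ be the set of sums of one, two or three basis vectors, repetitions allowed. It has fewer than $(m+1)^3$ elements. Put
\[
J=[N^{3/4}],\qquad\Phi(\bc)=\beta h_0^3\,\eta(\bc)\xi(\bc)^2/q_1\in\R/\Z .
\]
For $\bd\in\mathcal{D}$, replace $\bc$ by $\bc+jh_0\bd$ in \eqref{dual} and average over $1\le j\le J$. This leaves $K_0$ unchanged and moves the argument of $\psi$ by $\lle N^{-1/4}$. Since $\Gamma$ has $q$ points in each cube of side $q$, we obtain
\begin{equation}\label{shift}
S\lle qN^{-1/4}+\frac qJ\sup_f\Bigl|\sum_{j\le J}e\bigl(\Phi(\bd)j^3+f(j)\bigr)\Bigr|,
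\end{equation}
where $f$ runs over the real polynomials of degree at most $2$.

By Dirichlet's theorem there is a reduced fraction $a/k_\bd$ with $k_\bd\le J^3q^{-\theta}$ and $|k_\bd\Phi(\bd)-a|\le q^\theta J^{-3}$. Weyl's inequality \cite[Lemma 2.4]{V2} bounds the sum over $j$ by
\[
O\bigl(J^{1+\eps}(k_\bd^{-1}+J^{-1}+k_\bd J^{-3})^{1/4}\bigr).
\]
The lemma therefore follows from \eqref{shift} if $k_\bd>q^\theta$ for some $\bd\in\mathcal{D}$. We suppose that this is not so, and derive a contradiction.

Let $k$ be the product of all $k_\bd$. By the choice of $\theta$, we have $k\le N^{1/8}$ and
\[
\|k\Phi(\bd)\|\le N^{1/8}J^{-3}\ll N^{-17/8}\qquad(\bd\in\mathcal{D}).
\]
Write $\xi_i=\xi(\bc_i)$ and $\eta_i=\eta(\bc_i)$. Polarization gives
\[
\Phi(2\bc_i+\bc_l)-\Phi(2\bc_i)-2\Phi(\bc_i+\bc_l)+2\Phi(\bc_i)+\Phi(\bc_l)=\frac{2\beta h_0^3(2\eta_i\xi_i\xi_l+\xi_i^2\eta_l)}{q_1}.
\]
Fix $i$, and choose $\by\in\Lambda$ with
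\[
\lambda(\by)=4k\beta h_0^4\eta_i\xi_i,\qquad\ell(\by)=2k\beta h_0^4\xi_i^2 .
\]
Then \eqref{id2} shows that $\|\bc_l\cdot\by/q^2\|\ll N^{-17/8}$ for all $l$. By \eqref{kernel}, we may change $\by$ by any element of $q^2\Gamma^*$ without changing $\lambda(\by)$ or $\ell(\by)$. We can therefore arrange that $|\bc_l\cdot\by|\ll q^2N^{-17/8}$ for all $l$. Expanding $\by$ in the dual basis, we find from \eqref{bases} that
\[
|\by|\lle qN^{-9/8}.
\]
As $\kappa$ is small, the last statement in \eqref{bases} forces $\by=\mathbf{0}$. Hence $\ell(\by)=0$, and so $q_1\mid k\xi_i^2$. This holds for every $i$. Since $\xi$ is surjective, no prime factor of $q_1$ divides all $\xi_i$, and it follows that $q_1\mid k$. But $q_1\ge q^{1-\kappa}>N^{1/8}\ge k$, a contradiction.

\subsection{The zero frequency}

\begin{lem}\label{burgess}
If $s\le q^\kappa$, then
\[
S(0,s)-\frac1{sq^{m-1}}\int_{\R^m}\Omega(\by)\,d\by\lle q^{1-\theta/5}.
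\]
\end{lem}

\emph{Proof.} Let $\Lambda_s$ be the sublattice of $\Lambda$ on which $s\mid\lambda$. It has index $s$, and it contains $s\Lambda$ and $q\Z^m$. Hence it has a basis of length $\lle q/N$, and $\ell$ maps it onto $\Z/q\Z$. Put $L(\by)=-\bar b\,\ell(\by)-Q(\ba)$. Counting the roots of \eqref{roots} with Jacobi symbols, we have
\[
S(0,s)=\sum_{d\mid q}T_d,\qquad T_d=\sum_{\by\in\Lambda_s}\Omega(\by)\Bigl(\frac{L(\by)}d\Bigr).
\]

First let $d\le N^{1/2}$. The lattice $d\Lambda_s$ has a fundamental cell of diameter $\lle qN^{-1/2}$. The sum of $\Omega$ over any coset of $d\Lambda_s$ therefore differs from $(d^msq^{m-1})^{-1}\int\Omega$ by $\lle d^{-m}qN^{-1/2}$. On the $d^m$ cosets in $\Lambda_s$, the function $L$ takes each value modulo $d$ equally often. Thus, up to errors $\lle qN^{-1/2}$, the sum $T_1$ equals the main term, and $T_d$ vanishes for $1<d\le N^{1/2}$.

Now let $d>N^{1/2}$. We need a bound for the lattice $\Lambda'=\{\by\in\Lambda:d\mid\ell(\by)\}$. Its determinant is $q^{m-1}d$, and $q^2\Gamma^*\subset\Lambda'\subset\Lambda$. By \eqref{bases}, its successive minima satisfy $q/N\lle m_i\lle qN$. Hence, for $0\le j<m$,
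\[
m_1\cdots m_j\gge\max\Bigl(\Bigl(\frac qN\Bigr)^j,\frac{q^{m-1}d}{(qN)^{m-j}}\Bigr)\ge q^{j-1}d^{1/2},
\]
where we took the geometric mean and used $N^m=q$. By \eqref{count}, when $Z\ge1$, the number of points of a coset of $\Lambda'$ in a cube of side $O(Zq)$ is
\begin{equation}\label{coset}
\lle Z^{m-1}qd^{-1/2}+Z^mqd^{-1}.
\end{equation}

Put $A=[N^{1/4}]$, and let $\mathcal{P}$ be the set of primes in $(A,2A]$ that do not divide $q$. Then $\#\mathcal{P}\gge A$. By Lemma \ref{unit} there is a vector $\be\in\Lambda_s$ with $|\be|\lle q/N$ for which $L_0=-\bar b\,\ell(\be)$ is a unit. Replace $\by$ by $\by+\pi j\be$ in $T_d$, and average over $\pi\in\mathcal{P}$ and $1\le j\le A$. The shifts have length $\lle qN^{-1/2}$, and therefore
\begin{equation}\label{Td}
T_d\lle qN^{-1/2}+\frac1{A^2}\sum_{u\bmod d}\nu(u)|U(u)|,\qquad U(u)=\sum_{j\le A}\Bigl(\frac{u+j}d\Bigr).
\end{equation}
Here $\nu(u)$ is the number of pairs $(\by,\pi)$ with $\by\in\Lambda$ in the support of $\Omega$, $\pi\in\mathcal{P}$ and $L(\by)\equiv\pi L_0u\bmod d$. We claim that
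\begin{equation}\label{three}
\sum_u\nu(u)\ll qA,\qquad\sum_u\nu(u)^2\lle q^2Ad^{-1/2},\qquad\sum_u|U(u)|^{4m}\lle A^{4m}d^{1/2}.
\end{equation}

The first bound is clear. The second sum counts the solutions of $\pi'L(\by)\equiv\pi L(\by')\bmod d$. If $\pi=\pi'$, then $\by'\in\by+\Lambda'$, and \eqref{coset} with $Z=1$ gives a contribution $\lle Aq^2d^{-1/2}$. Now fix $\pi\ne\pi'$. The vector $\pi'\by-\pi\by'$ lies in a fixed coset of $\Lambda'$ and in a cube of side $O(Aq)$. It determines $\by$ modulo $\pi\Lambda$, and this leaves $O(qA^{-m})$ choices for the pair $\by,\by'$, because $\pi\Lambda$ has a basis of length $O(q)$. By \eqref{coset} with $Z=A$, the number of pairs is $\lle q^2(A^{-1}d^{-1/2}+d^{-1})$. Since $A\le d^{1/2}$, summation over $\pi,\pi'$ gives the second bound.

For the third, expand the power into a sum over $j_1,\dots,j_{4m}$. There are $O(A^{2m})$ tuples in which no value occurs exactly once. They contribute $O(A^{2m}d)$, which is acceptable since $A^{2m}\asymp q^{1/2}$. If $j_1$, say, occurs only once, then the sum over $u$ factors over the primes $p\mid d$. By Weil's bound, the factor at $p$ is at most $4m\sqrt p$ in modulus, unless $p$ divides some $j_1-j_i$ with $i\ge2$. The sum over $u$ is therefore $\ll d^{1/2+\eps}\prod_{i\ge2}(d;j_1-j_i)$. As $\sum_{1\le j\le A}(d;j)\ll Ad^\eps$, this proves \eqref{three}.

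By H\"older's inequality,
\[
\sum_u\nu(u)|U(u)|\le\Bigl(\sum_u\nu(u)\Bigr)^{1-\frac1{2m}}\Bigl(\sum_u\nu(u)^2\Bigr)^{\frac1{4m}}\Bigl(\sum_u|U(u)|^{4m}\Bigr)^{\frac1{4m}}\lle qA^{2-\frac1{4m}} .
\]
Hence \eqref{Td} gives $T_d\lle q^{1-1/(16m^2)}$, and summation over $d\mid q$ completes the proof.

\subsection{Removing the weights}\label{remove}

We now prove Theorem \ref{thm5}. Fix $\kappa$ so small that the bounds in Lemmas \ref{weyl} and \ref{burgess} are $O(q^{1-\kappa})$. For $s>q^\kappa$ we use the trivial estimate $S(h,s)\ll q^{1+\eps}/s$. For a good point $\ba$ and $0\le h\le q^\kappa$ this gives
\[
\sum_{s\mid q}\mu(s)S(h,s)=\mathbf{1}_{h=0}\,\frac{\varphi(q)}{q^m}\int\Omega+O(q^{1-\kappa+\eps}).
\]
The left hand side is the $h$-th Fourier coefficient $\hat\omega(h)$ of the measure $\omega$ on $\R/\Z$ that places mass $\Omega(\by)$ at $w/q$, for each $\by\in\Lambda$ coprime to $q$ and each solution $w\bmod q$ of \eqref{cong2}. The Erd\H os--Tur\'an inequality \cite[Chapter 1]{Mo} states that for every arc $\mathcal{I}$ and every $H\ge1$,
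\[
\omega(\mathcal{I})-|\mathcal{I}|\,\hat\omega(0)\ll\frac{\hat\omega(0)}H+\sum_{1\le h\le H}\frac{|\hat\omega(h)|}h .
\]
Write $\mathcal{B}=I\times\mathcal{B}'$, and apply this with $\mathcal{I}=q^{-1}I$ and $H=q^\kappa$. The indicator function of $\mathcal{B}'$ lies between two admissible weights $\Omega$ whose integrals are $\vol\mathcal{B}'+O(q^{m-\kappa})$. Hence the number of solutions in $\mathcal{B}$ with $\by\in\Lambda$ and $(\by;q)=1$ is
\[
\varphi(q)q^{-m-1}\vol\mathcal{B}+O(q^{1-\kappa+\eps}).
\]
For each of the $O(q^{m-2-\kappa})$ points that are not good, the same formula holds with error $O(q^{1+\eps})$. Summing over $\mathcal{C}(q)$ and taking $\tau=\kappa/2$, we find that the number of solutions in $\mathcal{B}$ with $(\by;q)=1$ is
\begin{equation}\label{primitive}
\#\mathcal{C}(q)\,\varphi(q)q^{-m-1}\vol\mathcal{B}+O(q^{m-1-\tau}).
\end{equation}
After enlarging the implied constant, this holds for small $q$ as well.

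Finally, suppose that $(\by;q)=s$. The congruence \eqref{cong2} holds modulo $s^2$ if and only if $s\mid w$. On writing $(w,\by)=s(w',\by')$, the remaining condition becomes \eqref{cong2} for $(w',\by')$ with $q/s$ in place of $q$, and we have $(\by';q/s)=1$. The sides of $s^{-1}\mathcal{B}$ have length at most $q/s$. We apply \eqref{primitive} and sum over $s\mid q$ to obtain Theorem \ref{thm5}.

\section{The asymptotic formula}\label{final}

\subsection{Integral points}

We prove Theorem \ref{thm4}, and may suppose that $\|W\|=1$. Let $\rho>0$ be small in terms of $m$ and $\tau$, and put
\[
T=B^{1-\rho},\qquad Y=B^{100m\rho},\qquad R=B^{1-101m\rho}.
\]
Call $t$ \emph{typical} if $T<|t|\le B$ and $t_0\le Y$. By Lemma \ref{tails}, the other values of $t$ contribute $O(B^{m-\rho/3})$.

Let $t$ be typical, and put $q=t_1$ and $k=Mt_0^2$. Then $(k;q)=1$ and $q\ge T/Y\ge R$. The set $\mathcal{S}_t$ is defined by a condition modulo $k$ together with \eqref{cong2}, where $b=t/q$. Represent each admissible class modulo $k$ by a vector $(w_1,\by_1)$ divisible by $q^2$, and write $(w,\by)=(w_1,\by_1)+k(w',\by')$. Then $(w',\by')$ is subject to \eqref{cong2} with $b\bar k$ in place of $b$. By Theorem \ref{thm5}, every half-open cube of side $R$ contains
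\[
\gamma(t)t^{-2}R^{m+1}+O(k^{m+1}B^{m-1-\tau})
\]
points of $\mathcal{S}_t$.

The function $(w,\by)\mapsto W(\bz(w,t,\by)/B)$ is supported in $[-B,B]^{m+1}$, and its Lipschitz constant is $O(Bt^{-2})=O(B^{2\rho-1})$. We cover its support by $O((B/R)^{m+1})$ cubes of side $R$, and put
\[
\mathcal{J}(u)=u^{-2}\int_{\R^{m+1}}W\bigl(\bz(w,u,\by)\bigr)\,dw\,d\by .
\]
This gives
\[
\sum_{(w,\by)\in\mathcal{S}_t}W\Bigl(\frac{\bz(w,t,\by)}B\Bigr)=B^{m-1}\gamma(t)\mathcal{J}\Bigl(\frac tB\Bigr)+O\bigl(RB^{m-2+4\rho+\eps}+B^{m-1-\tau+O(\rho)}\bigr),
\]
where the constant in $O(\rho)$ depends only on $m$. For small $\rho$ the error is $O(B^{m-1-\rho})$.

It remains to sum the main term over the typical $t$. By \eqref{real} we have $\mathcal{J}(u)\ll\log(2/|u|)$. There are $O(BY^{-1/3})$ integers $0<|t|\le B$ with $t_0>Y$, so we may extend the sum to all $T<|t|\le B$ at a cost of $O(B^{m-\rho})$. On each of the two intervals $B^{-\rho}\le|u|\le1$, the function $\mathcal{J}$ has Lipschitz constant $O(B^{5\rho})$. Lemma \ref{mean} and partial summation yield
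\begin{align*}
\sum_{T<|t|\le B}\gamma(t)\mathcal{J}\Bigl(\frac tB\Bigr)&=\mathfrak{S}B\int_{B^{-\rho}<|u|\le1}\mathcal{J}(u)\,du+O(B^{11/12+5\rho})\\
&=\mathfrak{S}B\int W\,d\mu_\infty+O(B^{1-\rho/2}).
\end{align*}
This proves Theorem \ref{thm4} with $\delta'=\rho/3$.

\subsection{Rational points}

Let $V(B)$ be the number of integral zeros of $G$ in $[-B,B]^n$ with $t\ne0$. In the coordinates of \eqref{F}, these are the zeros of $F$ in $\mathcal{L}\cap B\mathcal{K}$ with $t\ne0$, where $\mathcal{L}\subset\Q^n$ is a lattice and $\mathcal{K}$ is the unit ball of a norm. After rescaling the substitution, we may suppose that $M\Z^n\subset\mathcal{L}\subset\Z^n$ for some $M$. By homogeneity, Theorem \ref{thm4} applies to weights supported in any fixed bounded set.

Let $0<\vartheta\le1/2$. There are functions $W^\pm$ with $\|W^\pm\|\ll\vartheta^{-1}$ and
\[
\mathbf{1}_{(1-\vartheta)\mathcal{K}}\le W^-\le\mathbf{1}_{\mathcal{K}}\le W^+\le\mathbf{1}_{(1+\vartheta)\mathcal{K}} .
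\]
Since $\mu_\infty(r\mathcal{K})=r^m\mu_\infty(\mathcal{K})$, their integrals are $\mu_\infty(\mathcal{K})+O(\vartheta)$. We apply Theorem \ref{thm4} to each class in $\mathcal{L}/M\Z^n$ and take $\vartheta=\frac12B^{-\delta'/2}$. For $B\ge1$ this gives
\[
V(B)=B^m\mu_\infty(\mathcal{K})\prod_p\mu_p(\mathcal{L}\otimes\Z_p)+O(B^{m-\delta'/2}).
\]
The Leray forms of $F$ and $G$ differ by a non-zero rational factor. By the product formula, the constant here is therefore $\sigma_\infty\prod_p\sigma_p$. The product converges absolutely by Lemma \ref{mean}. Each factor is positive, because every neighbourhood of the origin contains a non-empty open part of the cone with $t\ne0$.

A rational point corresponds to two primitive vectors, so
\[
N(P)=\frac12\sum_{d\le P^{1/m}}\mu(d)V(P^{1/m}/d)=\frac{\sigma_\infty}{2\zeta(m)}\prod_p\sigma_p\cdot P+O(P^{1-\delta'/(2m)}).
\]
This completes the proof of Theorem \ref{thm1}, and hence of Theorem \ref{thm3}.

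\end{document}
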